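\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\begin{document}
\title[Singular sets for quasimonotone parabolic systems]{Fractional differentiability and singular sets\\ for quasimonotone parabolic systems}
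\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of nondegenerate, strictly quasimonotone parabolic systems with $p$-growth, $p>2n/(n+2)$, have a singular set of parabolic Hausdorff dimension strictly less than $n+2$. The same holds for parabolic minimizers of strongly quasiconvex integrals. Under a scale-invariant continuity assumption, the Minkowski dimension is also less than $n+2$. These bounds follow from fractional differentiability of the spatial gradient, which we obtain also for degenerate systems, and for all $p>1$ when the solution is slightly better than square integrable. The proof combines a time-dependent affine projection, a hole-filling argument across scales, and a regularity criterion on intrinsic cylinders.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Informal summary of results}
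This paper concerns the size of the singular set of solutions $u:\Omega_T\to\R^N$ to
\begin{equation}\label{eq}
\partial_tu-\Div a(x,t,Du)=0\quad\text{in }\Omega_T:=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $n\ge2$ and $N\ge1$. The vector field $a$ has $p$-growth, but it need not be monotone. We assume only that it is \emph{quasimonotone}, the analogue for systems of Morrey's quasiconvexity. The singular set $\Sigma$ is the complement of the largest open subset of $\Omega_T$ on which $Du$ is locally H\"older continuous.

For monotone systems, bounds on the dimension of $\Sigma$ come from difference quotients. One compares $u$ with its translates, deduces that $Du$ has full or fractional derivatives, and estimates the set of its non-Lebesgue points. See Mingione~\cite{Min} for elliptic systems with H\"older coefficients, and Duzaar and Mingione~\cite{DM} and Duzaar, Mingione and Steffen~\cite{DMS} for parabolic systems.

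Quasiconvexity and quasimonotonicity compare a map only with affine maps, so this argument is unavailable. They do suffice to prove that $\Sigma$ has measure zero. This was shown by Evans~\cite{Ev} for minimizers, by Fuchs~\cite{Fu} and Hamburger~\cite{Ham} for elliptic systems, and by B\"ogelein, Duzaar and Mingione~\cite{BDM} for parabolic systems. Related partial regularity theorems are in~\cite{Bau,OSS}, and existence results are in~\cite{Zh,Hun}. Whether the dimension of $\Sigma$ is less than that of the ambient space was a long-standing question already for minimizers. Kristensen and Mingione~\cite{KM} answered it for Lipschitz minimizers. De Filippis, Kristensen, Mingione and Strong~\cite{DKMS} have recently removed the Lipschitz assumption, for nondegenerate integrands with $p\ge2$. They discovered that the Caccioppoli inequality relative to affine maps improves itself to fractional differentiability of the gradient.

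To our knowledge, no dimension bound was known for the evolution problem. It has an additional difficulty when $p\ne2$. The parabolic Caccioppoli inequality has uniform constants only on cylinders whose duration depends on the local size of $Du$. There is then no fixed geometry in which to apply the square function estimates used in~\cite{KM,DKMS}.

We settle the parabolic question. Theorem~\ref{t.frac} gives fractional differentiability of $Du$ in space and time, and Theorem~\ref{t.sing} gives the dimension bounds. Both apply to quasimonotone systems and to parabolic minimizers of quasiconvex integrals.

\subsection{Hypotheses and statement of the main results}
Fix $p>1$, $\mu\in[0,1]$, $0<\nu\le L$, $\beta\in(0,1]$ and $H\ge0$, and write $\data:=(n,N,p,\nu,L)$. For $\xi\in\R^{N\times n}$ set
\[
\br\xi:=\mu+|\xi|,\qquad V(\xi):=(\mu^2+|\xi|^2)^{\frac{p-2}4}\xi .
\]
For $z=(x,t)$, let $K_r(x):=x+(-r,r)^n$ and $Q_r(z):=K_r(x)\times(t-r^2,t+r^2)$. These cylinders are the balls of the parabolic metric, and $\dim_{\mathcal P}$ is the corresponding Hausdorff dimension. Thus $\dim_{\mathcal P}\Omega_T=n+2$.

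The field $a:\Omega_T\times\R^{N\times n}\to\R^{N\times n}$ is measurable and satisfies the following conditions for all values of the variables.
\begin{enumerate}
\item[(A1)] $|a(z,\xi)|\le L\br\xi^{p-1}$ and $|a(z,\xi)-a(z,\zeta)|\le L(\mu+|\xi|+|\zeta|)^{p-2}|\xi-\zeta|$.
\item[(A2)] $|a(x,t,\xi)-a(y,t,\xi)|\le H|x-y|^\beta\br\xi^{p-1}$.
\item[(A3)] One of two alternatives holds. Either $a$ is strictly quasimonotone, that is,
\begin{equation}\label{QM}\tag{QM}
\int_{\R^n}a(z,\xi+D\phi(y))\cdot D\phi(y)\,dy\ge\nu\int_{\R^n}(\br\xi+|D\phi|)^{p-2}|D\phi|^2\,dy
\end{equation}
for all $\phi\in C_0^\infty(\R^n;\R^N)$. Or $a=D_\xi F$, where $F(z,0)=0$ and $F$ is strongly quasiconvex, that is, for all such $\phi$,
\begin{equation}\label{QC}\tag{QC}
\int_{\R^n}\bigl[F(z,\xi+D\phi(y))-F(z,\xi)\bigr]dy\ge\nu\int_{\R^n}(\br\xi+|D\phi|)^{p-2}|D\phi|^2\,dy .
\end{equation}
\end{enumerate}
A \emph{solution} means a weak solution in case \eqref{QM} and a parabolic minimizer in case \eqref{QC}; see Definition~\ref{d.sol}. The first theorem requires no continuity of $a$ in time.

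\begin{theorem}[Fractional differentiability]\label{t.frac}
Let $p>1$, assume \textup{(A1)--(A3)}, and let $u$ be a solution. If $p\ge2$, put $q:=\gamma:=2$. If $p<2$, assume that $u\in L^q_{\rm loc}(\Omega_T)$ for some $q\in(2,\infty)$, and put $\gamma:=p(q-2)/(q-p)$. There is $\sigma_0=\sigma_0(\data)\in(0,1]$ such that the following holds with
\begin{equation}\label{e.exp}
\sigma:=\min\{\sigma_0,\beta,\gamma\},\qquad \theta:=\frac{4\sigma}{4+(p-1)(n+2)+2\sigma}.
\end{equation}
If $Q_{4R}\Subset\Omega_T$ and $|h|\le R\le1$, then
\begin{equation}\label{e.space}
\fint_{Q_R}\bigl|V(Du(x+h,t))-V(Du(x,t))\bigr|^2dz\le C\Bigl(\frac{|h|}R\Bigr)^{\sigma}\fint_{Q_{4R}}\Bigl(1+|Du|^p+\Bigl|\frac uR\Bigr|^q\Bigr)dz,
\end{equation}
where $C=C(\data,H,\beta,q)$. Moreover, for each compact $\cK\subset\Omega_T$ there is $C_u<\infty$ such that
\begin{equation}\label{e.spacetime}
\int_{\cK}\bigl|V(Du(x+h,t+\tau))-V(Du(x,t))\bigr|^2dz\le C_u\bigl(|h|+|\tau|^{1/2}\bigr)^\theta
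\end{equation}
for all sufficiently small $h$ and $\tau$.
\end{theorem}

\begin{remark}\label{r.q}
If $2n/(n+2)<p<2$, the assumption on $u$ is automatic. The parabolic Sobolev inequality \cite[Chapter I]{DiB} gives it with $q=p(n+2)/n$, for which $\gamma=(p(n+2)-2n)/2$. For every $p>1$, estimate \eqref{e.spacetime} implies $V(Du)\in W^{s,2}_{\rm loc}(\Omega_T)$ for $s<\theta/4$. Hence $Du\in L^{p(1+\eps)}_{\rm loc}$ for some $\eps>0$. For higher integrability with measurable coefficients, see \cite{KL} and, when $p\le2n/(n+2)$, \cite{BDGL}.
\end{remark}

The estimates of $\Sigma$ use two further conditions.
\begin{enumerate}
\item[(A4)] $|a(x,t,\xi)-a(x,s,\xi)|\le H|t-s|^{\beta/2}\br\xi^{p-1}$, and $D_\xi a$ exists and is continuous on $\Omega_T\times\{\xi:\br\xi>0\}$.
\item[(A5)] There is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that, for all $z$ and all $\xi$ with $\br\xi>0$,
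\begin{equation}\label{e.mod}
|D_\xi a(z,\zeta)-D_\xi a(z,\zeta')|\le\br\xi^{p-2}\omega\Bigl(\frac{|\zeta-\zeta'|}{\br\xi}\Bigr)\quad\text{if }|\zeta-\xi|,|\zeta'-\xi|\le\frac{\br\xi}2 .
\end{equation}
\end{enumerate}
For example, (A5) holds if $|D_\xi^2a(z,\xi)|\le C\br\xi^{p-3}$. Let $\cN$ be the set of $z\in\Omega_T$ for which no $\xi$ satisfies
\begin{equation}\label{e.leb}
\lim_{r\to0}\fint_{Q_r(z)}|V(Du)-V(\xi)|^2=0,
\end{equation}
and let $\cZ$ be the set where \eqref{e.leb} holds with $\xi=0$.

\begin{theorem}[Singular set]\label{t.sing}
Let $p>2n/(n+2)$, assume \textup{(A1)--(A4)}, and let $u$ be a solution. Let $\theta=\theta(\data,\beta)>0$ be given by \eqref{e.exp} and Remark~\ref{r.q}.
\begin{enumerate}
\item[(i)] We have $\dim_{\mathcal P}\cN\le n+2-\theta$. If $\mu>0$, then $\Sigma\subset\cN$, and therefore
\[
\dim_{\mathcal P}\Sigma\le n+2-\theta .
\]
If $\mu=0$, then $\Sigma\subset\cN\cup\cZ$.
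\item[(ii)] Suppose that $\mu>0$ and \textup{(A5)} holds. For each compact $\cK\subset\Omega_T$ there is $C_u<\infty$ such that, for all small $\rho>0$,
\[
\Bigl|\bigcup_{z\in\Sigma\cap\cK}Q_\rho(z)\Bigr|\le C_u\,\rho^{b\theta},\qquad b:=\frac{2p}{2p+(n+4)|p-2|}.
\]
Thus $\Sigma\cap\cK$ has upper parabolic Minkowski dimension at most $n+2-b\theta$.
\end{enumerate}
\end{theorem}

\begin{remark}
When $\mu=0$, our hypotheses give no linearization at $\xi=0$, and we make no claim about the points of $\cZ$. In \cite{BDM} such points are treated by assuming that $a$ behaves like the $p$-Laplacian near the origin. Whenever a criterion of that kind gives regularity at the points satisfying \eqref{e.leb}, part (i) bounds the dimension of all of $\Sigma$.
\end{remark}

\begin{remark}
Time-independent solutions are included. For $p>2n/(n+2)$, the theorems therefore extend the differentiability and dimension results of \cite{DKMS} to subquadratic growth and to quasimonotone elliptic systems. Unlike \cite{DKMS}, we do not allow the coefficients to depend on $u$. We do not claim that our exponents are optimal.
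\end{remark}

\subsection{An overview of the approach}
As in \cite{DKMS}, the aim is to bound the oscillation of $Du$ below a scale $r$ by its oscillation at scales comparable to $r$. We do this without dividing the time axis into short intervals.

On a cube of radius $r$, we subtract from $u(\cdot,t)$ its weighted $L^2$ projection onto the affine maps. The weight is the cutoff function itself. This is an affine version of the weighted means of Giaquinta and Struwe~\cite{GS}. By orthogonality, the time derivative of the projection drops out of the energy identity. We can therefore integrate over a time interval of length one, and the parabolic term contributes only a positive power of $r$.

The remaining terms are purely spatial. We measure oscillation by the gap in Jensen's inequality for the convex function $(\mu^2+|\xi|^2)^{p/2}$. These gaps add exactly under subdivision of a cube, for every $p>1$ and $\mu\ge0$. This identity takes the place of the square function estimates. After averaging over the centres of the cubes, we find that the total gap decreases by a fixed factor over a fixed number of scales.

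\subsection{Intrinsic geometry}
Localization in time is needed only for the regularity criterion. Near an affine map of slope $\xi$, the diffusion coefficient has size $\lambda^{p-2}$, where $\lambda=\br\xi$. Following DiBenedetto and Friedman~\cite{DF}, we therefore use the cylinders
\[
Q_r^\lambda(z_0):=K_r(x_0)\times(t_0-\lambda^{2-p}r^2,\,t_0+\lambda^{2-p}r^2).
\]
Under (A5), the smallness threshold on these cylinders does not depend on $\xi$. Returning to standard cylinders costs only a power of $\lambda$. A cylinder centred at a singular point must then carry either substantial oscillation or large energy. Counting such cylinders gives the Minkowski bound.

\subsection{Outline of the paper}
Section~\ref{s.prelim} contains the preliminaries, including a G\aa rding inequality common to \eqref{QM} and \eqref{QC}. Section~\ref{s.excess} develops the inequalities across scales, and Section~\ref{s.frac} proves Theorem~\ref{t.frac}. Section~\ref{s.eps} establishes the regularity criterion, and Section~\ref{s.sing} proves Theorem~\ref{t.sing}.

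\section{Preliminaries}\label{s.prelim}

\subsection{Notation}
We write $(g)_E=\fint_Eg$ for the mean of $g$ over $E$. Centres at the origin are omitted. Affine maps are affine functions of $x$ alone. The symbol $\simeq$ denotes two-sided bounds with constants depending only on $n,N,p$. We put $\bar p:=\max\{p,2\}$ and $\underline p:=\min\{p,2\}$.

\subsection{Shifted power functions}
For $m\ge0$, define the convex increasing function
\[
\varphi_m(s):=\int_0^s(m+s')^{p-2}s'\,ds',\qquad s\ge0 .
\]
The following elementary estimates hold uniformly in $m$, for all $\Lambda,\eps>0$:
\begin{gather}
\varphi_m(s)\simeq s\varphi_m'(s),\qquad \varphi_m(\Lambda s)\le\max\{\Lambda,\Lambda^{\bar p}\}\varphi_m(s),\label{e.phi}\\
(m+s)^p\le C\bigl(m^p+\varphi_m(s)\bigr),\label{e.phi2}\\
\varphi_m'(s)s'+\varphi_m'(s')s\le\eps\varphi_m(s)+C_\eps\varphi_m(s').\label{e.young}
\end{gather}
Set
\[
W(\xi):=\tfrac1p(\mu^2+|\xi|^2)^{p/2},\qquad W(\zeta|\xi):=W(\zeta)-W(\xi)-DW(\xi)\cdot(\zeta-\xi).
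\]
The map $V$ is a homeomorphism of $\R^{N\times n}$, and we have the standard equivalences (see \cite{AF,DE})
\begin{equation}\label{e.V}
W(\zeta|\xi)\simeq\varphi_{\br\xi}(|\zeta-\xi|)\simeq|V(\zeta)-V(\xi)|^2\simeq(\mu+|\xi|+|\zeta|)^{p-2}|\zeta-\xi|^2 .
\end{equation}

\subsection{Some elementary tools}
On a cube $K$ of radius $r$ we have $|v(x)-(v)_K|\le C\int_K|x-y|^{1-n}|Dv(y)|\,dy$. Jensen's inequality and \eqref{e.phi} turn this into the Poincar\'e inequality
\begin{equation}\label{e.poin}
\fint_K\varphi_m\Bigl(\frac{|v-(v)_K|}r\Bigr)\le C\fint_K\varphi_m(|Dv|),
\end{equation}
with $C$ independent of $m$. We also use the usual iteration lemma \cite[Lemma 6.1]{Giu}.

\begin{lemma}\label{l.iter}
Let $g:[\rho_1,\rho_2]\to[0,\infty)$ be bounded. Let $c\in[0,1)$, $A_0,A_1,A_2\ge0$ and $k_1,k_2>0$. Suppose that
\[
g(s)\le c\,g(s')+A_0+A_1(s'-s)^{-k_1}+A_2(s'-s)^{-k_2}
\]
for $\rho_1\le s<s'\le\rho_2$. Then
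\[
g(\rho_1)\le C(c,k_1,k_2)\bigl[A_0+A_1(\rho_2-\rho_1)^{-k_1}+A_2(\rho_2-\rho_1)^{-k_2}\bigr].
\]
\end{lemma}

\subsection{Weak formulation}
The notion of parabolic minimizer is due to Wieser~\cite{Wie}.

\begin{definition}\label{d.sol}
Let $u\in C([0,T];L^2(\Omega;\R^N))\cap L^p(0,T;W^{1,p}(\Omega;\R^N))$. In case \eqref{QM}, $u$ is a \emph{solution} if
\begin{equation}\label{e.weak}
\int_{\Omega_T}\bigl[-u\cdot\partial_t\phi+a(z,Du)\cdot D\phi\bigr]dz=0\quad\text{for all }\phi\in C_0^\infty(\Omega_T;\R^N).
\end{equation}
In case \eqref{QC}, $u$ is a \emph{solution} if, for all such $\phi$,
\begin{equation}\label{e.min}
\int_{\Omega_T}\bigl[-u\cdot\partial_t\phi+F(z,Du)\bigr]dz\le\int_{\Omega_T}F(z,Du-D\phi)\,dz .
\end{equation}
\end{definition}

Replacing $\phi$ by $\pm s\phi$ and letting $s\to0$, we see that \eqref{e.min} implies \eqref{e.weak}. So in case \eqref{QC},
\begin{equation}\label{e.min2}
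\int_{\Omega_T}\bigl[F(z,Du)-F(z,Du-D\phi)\bigr]dz\le\int_{\Omega_T}a(z,Du)\cdot D\phi\,dz .
\end{equation}
By density this holds for $\phi\in L^p(0,T;W_0^{1,p})$. We may multiply such a $\phi$ by the indicator of any set of times. Hence, for each $\phi$, \eqref{e.min2} also holds on almost every time slice.

Both notions of solution are invariant under the intrinsic scaling
\begin{equation}\label{e.scale}
\begin{gathered}
\tilde u(x,t):=\frac{u(x_0+rx,\,t_0+\lambda^{2-p}r^2t)}{\lambda r},\\
\tilde a(x,t,\zeta):=\lambda^{1-p}a(x_0+rx,\,t_0+\lambda^{2-p}r^2t,\,\lambda\zeta).
\end{gathered}
\end{equation}
This preserves $\nu$ and $L$. It replaces $\mu$ by $\mu/\lambda$, and $H$ by $H\bigl(r\max\{1,\lambda^{(2-p)/2}\}\bigr)^\beta$.

\begin{lemma}[Energy identity]\label{l.energy}
Let $u$ be a solution, $\ell$ a fixed affine map, $w:=u-\ell$, and $K\Subset\Omega$ a cube. Let $S$ be a linear operator that is bounded and symmetric on $L^2(K)$ and bounded from $W^{1,p}(K)$ to $W^{1,p}_0(K)$. Then $t\mapsto\int_Kw\cdot Sw\,dx$ is absolutely continuous, and
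\[
\frac12\frac d{dt}\int_Kw\cdot Sw\,dx=-\int_Ka(z,Du)\cdot D(Sw)\,dx\quad\text{for a.e. }t.
\]
\end{lemma}

\begin{proof}
Let a subscript $\epsilon$ denote mollification in time. Then $\partial_tw_\epsilon=\Div[a(\cdot,Du)]_\epsilon$ and $\partial_tw_\epsilon(t)\in L^2$. Test this equation with $Sw_\epsilon(t)\in W_0^{1,p}(K)\cap L^2(K)$. By symmetry of $S$, the left side becomes $\frac12\frac d{dt}\int_Kw_\epsilon\cdot Sw_\epsilon$. Now integrate in time and let $\epsilon\to0$. Locally in time, $w_\epsilon\to w$ in $C(L^2)\cap L^p(W^{1,p})$, and the fluxes converge in $L^{p/(p-1)}$.
\end{proof}

\subsection{A G\aa rding inequality}
The next lemma is the only use of (A3) in the proof of Theorem~\ref{t.frac}. It is a form of the computation behind Evans' Caccioppoli inequality~\cite{Ev}.

\begin{lemma}\label{l.garding}
There are $c_0,\kappa_0\in(0,1]$ and $C<\infty$, depending only on $\data$, with the following property. Let $u$ be a solution and $K=K_r(y)\Subset\Omega$, and suppose that $\kappa:=H(\sqrt n\,r)^\beta\le\kappa_0$. Let $\phi\in L^p(0,T;W_0^{1,p}(K))$. Then, for a.e.\ $t$ and every $\xi$,
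\begin{equation}\label{e.garding}
\begin{split}
c_0\fint_K\varphi_{\br\xi}(|Du-\xi|)\le{}&\fint_Ka(z,Du)\cdot D\phi\\
&+C\fint_K\varphi_{\br\xi}(|Du-\xi-D\phi|)+C\kappa\br\xi^p .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Put $m:=\br\xi$, $\varphi:=\varphi_m$, $X:=D\phi$ and $Z:=Du-\xi-X$. Let $a_0:=a(y,t,\cdot)$ and $\bar a(\zeta):=a_0(\xi+\zeta)-a_0(\xi)$. By (A1), $|\bar a(\zeta)|\le C\varphi'(|\zeta|)$. We first check that, for every $\eps>0$,
\begin{equation}\label{e.abar}
|\bar a(X+Z)-\bar a(X)|\le\eps\varphi'(|X|)+C_\eps\varphi'(|Z|).
\end{equation}
Let $\delta\in(0,1)$. If $|Z|\ge\delta|X|$, both $|\bar a(X+Z)|$ and $|\bar a(X)|$ are at most $C_\delta\varphi'(|Z|)$. Suppose that $|Z|<\delta|X|$. If $p\ge2$ or $|X|\le m/4$, then (A1) bounds the left side by $C(m+|X|)^{p-2}|Z|\le C\delta\varphi'(|X|)$. Otherwise it bounds it by $C|Z|^{p-1}\le C\delta^{p-1}\varphi'(|X|)$. Choosing $\delta$ small proves \eqref{e.abar}.

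By density, (A3) applies to $\phi(\cdot,t)$. In case \eqref{QM}, it gives, together with (A2),
\[
c\fint_K\varphi(|X|)\le\fint_Ka(z,Du)\cdot X+\fint_K|\bar a(X+Z)-\bar a(X)||X|+\kappa\fint_K\br{Du}^{p-1}|X| .
\]

In case \eqref{QC}, let $F_0:=F(y,t,\cdot)$ and $g(\zeta):=F_0(\xi+\zeta)-F_0(\xi)-a_0(\xi)\cdot\zeta$. Then $Dg=\bar a$, and $c\fint_K\varphi(|X|)\le\fint_Kg(X)$ because $(X)_K=0$. By (A2) and the slice form of \eqref{e.min2},
\begin{align*}
\fint_K\bigl[g(X+Z)-g(Z)\bigr]&=\fint_K\bigl[F_0(Du)-F_0(Du-X)\bigr]\\
&\le\fint_Ka(z,Du)\cdot X+\kappa\fint_K(\br{Du}+|X|)^{p-1}|X| .
\end{align*}
Also $|g(X)-g(X+Z)|+|g(Z)|\le C\bigl(\varphi'(|X|)+\varphi'(|Z|)\bigr)|Z|$.

In both cases we use \eqref{e.young}, and in the first also \eqref{e.abar}, and absorb the small multiples of $\fint_K\varphi(|X|)$. This gives
\[
c\fint_K\varphi(|X|)\le\fint_Ka(z,Du)\cdot X+C\fint_K\varphi(|Z|)+C\kappa\fint_K(m+|X|+|Z|)^p .
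\]
Apply \eqref{e.phi2} to the last term, and absorb $C\kappa\fint_K\varphi(|X|)$ by taking $\kappa_0$ small. Since $\varphi(|Du-\xi|)\le C\varphi(|X|)+C\varphi(|Z|)$, we obtain \eqref{e.garding}.
\end{proof}

\section{Excess inequalities across scales}\label{s.excess}

\subsection{A two-scale Poincar\'e inequality}
Divide a cube $K$ into $M^n$ congruent subcubes. Let $E_Mg$ be the function that equals the mean of $g$ on each of them. The next lemma says that fine oscillations of $Dv$ contribute little to $v$.

\begin{lemma}\label{l.twoscale}
For each $\eps>0$ there are an integer $M\ge2$ and $C<\infty$, depending only on $n,N,p,\eps$, such that
\[
\fint_K\varphi_m\Bigl(\frac{|v|}r\Bigr)\le\eps\fint_K\varphi_m(|Dv|)+C\fint_K\varphi_m(|E_MDv|)
\]
for all $m\ge0$, all cubes $K$ of radius $r$, and all $v\in W^{1,p}(K;\R^N)$ with $(v)_K=0$.
\end{lemma}

\begin{proof}
By scaling, assume $K=K_1$. We claim that for each $\eps'>0$ there is $M\ge2$ such that
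\begin{equation}\label{e.L1}
\fint_K|v|\le\eps'\fint_K|Dv|+M\fint_K|E_MDv|
\end{equation}
for all $v\in W^{1,1}(K)$ with mean zero. If not, there are $v_M$ with mean zero and
\[
\fint_K|v_M|=1,\qquad\fint_K|Dv_M|\le\frac1{\eps'},\qquad\fint_K|E_MDv_M|\le\frac1M .
\]
A subsequence converges in $L^1$ to some $v$ with $(v)_K=0$ and $\fint_K|v|=1$. For every matrix field $G\in C_0^\infty(K)$,
\[
\int_KDv_M\cdot G=\int_KE_MDv_M\cdot G+\int_KDv_M\cdot(G-E_MG)\longrightarrow0 .
\]
So $v$ is constant, a contradiction. This proves \eqref{e.L1}.

Let $j\ge1$ be an integer. By \eqref{e.phi} and \eqref{e.poin} on the subcubes of radius $1/j$,
\[
\fint_K\varphi_m(|v-E_jv|)\le\frac Cj\fint_K\varphi_m(|Dv|).
\]
Next, \eqref{e.L1} with $\eps'=j^{-n-1}$ gives
\[
|E_jv|\le j^n\fint_K|v|\le\frac1j\fint_K|Dv|+j^nM\fint_K|E_MDv| .
\]
By Jensen's inequality and \eqref{e.phi},
\[
\varphi_m(|E_jv|)\le\frac Cj\fint_K\varphi_m(|Dv|)+C(j^nM)^{\bar p}\fint_K\varphi_m(|E_MDv|).
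\]
The constants $C$ do not depend on $j$. Add the two estimates and take $j$ large.
\end{proof}

\subsection{The integrated excess}
For the rest of this section and in Section~\ref{s.frac}, $u$ is as in Theorem~\ref{t.frac}. Using \eqref{e.scale} with $\lambda=1$, we assume that $R=1$ and that $Q_4$ is centred at the origin. Put
\[
\cA:=\int_{Q_4}\bigl(1+|Du|^p+|u|^q\bigr)dz .
\]
Fix $\psi\in C_0^\infty(Q_3)$ with $0\le\psi\le1$ and $\psi=1$ on $Q_2$. For $0<r\le1/2$ define
\begin{gather*}
\xi_r(y,t):=(Du(\cdot,t))_{K_r(y)},\qquad e_r(y,t):=\fint_{K_r(y)}W(Du(x,t))\,dx-W(\xi_r(y,t)),\\
\cE(r):=\iint\psi(y,t)\,e_r(y,t)\,dy\,dt .
\end{gather*}
We usually suppress $t$. Since $e_r(y)=\fint_{K_r(y)}W(Du|\xi_r(y))$, \eqref{e.V} gives
\begin{equation}\label{e.e}
e_r(y)\simeq\fint_{K_r(y)}\varphi_{\br{\xi_r(y)}}(|Du-\xi_r(y)|)\simeq\fint_{K_r(y)}|V(Du)-V(\xi_r(y))|^2 .
\end{equation}
Also $0\le e_r(y)\le C\fint_{K_r(y)}(1+|Du|^p)$. By Fubini's theorem,
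\begin{equation}\label{e.crude}
\int_{-9}^9\int_{K_{7/2}}e_r\,dy\,dt\le C\cA\qquad(0<r\le1/2).
\end{equation}

The subcubes of $K_r(y)$ are $K_{r/M}(y+h_i)$, $i=1,\dots,M^n$, where $h_i\in K_r$. Their means $\xi_{r/M}(y+h_i)$ average to $\xi_r(y)$. Hence we have the exact identity
\begin{equation}\label{e.add}
d_{r,M}(y):=\frac1{M^n}\sum_iW\bigl(\xi_{r/M}(y+h_i)\big|\xi_r(y)\bigr)=e_r(y)-\frac1{M^n}\sum_ie_{r/M}(y+h_i).
\end{equation}

\begin{lemma}\label{l.E}
There is $C=C(n,N,p)$ such that the following holds. For $r\le1/2$ and $M\ge2$,
\begin{equation}\label{e.tele}
0\le\iint\psi\,d_{r,M}\le\cE(r)-\cE(r/M)+Cr\cA .
\end{equation}
For $r\le1/4$ and every $h\in K_r$,
\begin{equation}\label{e.shift}
\iint\psi(y,t)\,\bigl|V(Du(y+h,t))-V(\xi_r(y,t))\bigr|^2dy\,dt\le C\cE(2r)+Cr\cA .
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{e.add} by $\psi$, integrate, and substitute $y'=y+h_i$ in the $i$th term. Since $|\psi(y'-h_i,t)-\psi(y',t)|\le Cr$, \eqref{e.crude} gives \eqref{e.tele}.

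For \eqref{e.shift}, let $h'\in K_r$ and $y':=y+h'$. Then $K_r(y)\subset K_{2r}(y')$. Jensen's inequality for $\varphi_{\br{\xi_{2r}(y')}}$, with \eqref{e.V} and \eqref{e.e}, gives $|V(\xi_r(y))-V(\xi_{2r}(y'))|^2\le Ce_{2r}(y')$. Therefore
\[
|V(Du(y+h))-V(\xi_r(y))|^2\le2\bigl|V(Du(y'+h-h'))-V(\xi_{2r}(y'))\bigr|^2+Ce_{2r}(y').
\]
Multiply by $\psi(y,t)$ and integrate. On the right, change variables to $y'\in K_{7/2}$ and use $\psi(y,t)\le\psi(y',t)+Cr$. Finally average over $h'\in K_r$. As $h-K_r\subset K_{2r}$, the average of the first term on the right is at most $Ce_{2r}(y')$. Together with \eqref{e.crude}, this proves \eqref{e.shift}.
\end{proof}

\subsection{A Caccioppoli inequality on long cylinders}
For $x\in K_r(y)$, set
\[
v_{y,r}(x,t):=u(x,t)-(u(\cdot,t))_{K_r(y)}-\xi_r(y,t)(x-y).
\]
Fix $r_0\in(0,1/4]$ with $H(\sqrt n\,r_0)^\beta\le\kappa_0$, and put $\gamma_0:=\min\{\beta,\gamma\}\le1$.

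\begin{lemma}\label{l.long}
There is $C_0=C_0(\data)$ such that, for $r\le r_0$ and $\delta\in(0,1/2]$,
\[
\cE(r)\le C_0\delta\,\cE(2r)+\frac{C_0}{\delta^{\bar p}}\iint\psi\fint_{K_r(y)}\varphi_{\br{\xi_r(y)}}\Bigl(\frac{|v_{y,r}|}r\Bigr)dx\,dy\,dt+Cr^{\gamma_0}\cA,
\]
where $C=C(\data,H,\beta,q)$.
\end{lemma}

\begin{proof}
\emph{Step 1: The test function.}
Fix $y\in K_3$, and write $K=K_r(y)$, $\xi=\xi_r(y,t)$ and $v=v_{y,r}$. Let $\eta$ be a translate of a fixed cutoff, with $\eta\in C_0^\infty(K)$, $0\le\eta\le1$, $\eta=1$ on $K':=K_{(1-\delta)r}(y)$, and $|D\eta|\le C/(\delta r)$.

For $f\in L^1(K;\R^N)$, let $Pf$ be the affine map such that $\int_K\eta(f-Pf)\cdot\ell=0$ for all affine $\ell$. All norms on affine maps are equivalent and $\eta=1$ on $K_{r/2}(y)$. Hence
\[
\sup_K|Pf|^2\le C\fint_K\eta|Pf|^2=C\fint_K\eta f\cdot Pf .
\]
It follows that
\begin{equation}\label{e.P}
\sup_K|Pf|+r|DPf|\le C\fint_K|f|,
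\end{equation}
with $C$ independent of $\delta$.

The operator $Sf:=\eta(f-Pf)$ does not depend on $t$. It is symmetric, because
\[
\int_Kg\cdot Sf=\int_K\eta\,(g-Pg)\cdot(f-Pf).
\]
Let $\phi:=Su$. Lemma~\ref{l.energy} gives
\begin{equation}\label{e.time}
\int\psi(y,t)\fint_Ka(z,Du)\cdot D\phi\,dx\,dt=\frac12\int\partial_t\psi(y,t)\fint_K\eta|u-Pu|^2dx\,dt .
\end{equation}

\emph{Step 2: The spatial terms.}
Since $P$ fixes affine maps, $\phi=\eta(v-Pv)$. Thus
\[
Du-\xi-D\phi=(1-\eta)Dv+\eta\,DPv-(v-Pv)\otimes D\eta .
\]
By \eqref{e.P}, the last two terms are bounded by $C(\delta r)^{-1}\bigl(|v|+\fint_K|v|\bigr)$. Lemma~\ref{l.garding}, Jensen's inequality, \eqref{e.phi} and \eqref{e.e} now give, for a.e.\ $t$,
\begin{align*}
c\,e_r(y)\le{}&\fint_Ka(z,Du)\cdot D\phi+\frac C{|K|}\int_{K\setminus K'}|V(Du)-V(\xi)|^2\\
&+\frac C{\delta^{\bar p}}\fint_K\varphi_{\br\xi}\Bigl(\frac{|v|}r\Bigr)+CHr^\beta\fint_K(1+|Du|^p),
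\end{align*}
where $c$ and $C$ depend only on $\data$. Multiply by $\psi(y,t)$ and integrate in $t$ and $y$. The last term contributes at most $CHr^\beta\cA$. In the second term, write $x=y+h$ and apply \eqref{e.shift} for each $h$. Since $|K\setminus K'|\le n\delta|K|$, this term contributes at most $C\delta\cE(2r)+Cr\cA$.

\emph{Step 3: The parabolic term.}
The map $Pu$ minimizes $\int_K\eta|u-\ell|^2$ among affine $\ell$. By \eqref{e.time}, the first term contributes at most a constant times
\[
J:=\iint_{Q_3}\fint_{K_r(y)}\bigl|u-(u(\cdot,t))_{K_r(y)}\bigr|^2dx\,dy\,dt .
\]
If $p\ge2$, Poincar\'e's inequality gives $J\le Cr^2\cA$. If $p<2$, use $s^2\le\Lambda^{2-p}s^p+\Lambda^{2-q}s^q$ with $\Lambda=r^{-p/(q-p)}$. Then
\[
J\le C\Lambda^{2-p}r^p\int_{Q_4}|Du|^p+C\Lambda^{2-q}\int_{Q_4}|u|^q\le Cr^\gamma\cA .
\]
Collecting the contributions proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{t.frac}}\label{s.frac}

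\subsection{Decay of the integrated excess}
Fix $\delta$ in Lemma~\ref{l.long} so that $C_0\delta\le1/4$. On the $i$th subcube of $K_r(y)$ we have $E_MDv_{y,r}=\xi_{r/M}(y+h_i)-\xi_r(y)$. Apply Lemma~\ref{l.twoscale} with $\eps=\eps(\data)$ small, and use \eqref{e.V} and \eqref{e.e}. We obtain $M\ge2$ and $C_1\ge1$, depending only on $\data$, such that
\[
\frac{C_0}{\delta^{\bar p}}\fint_{K_r(y)}\varphi_{\br{\xi_r(y)}}\Bigl(\frac{|v_{y,r}|}r\Bigr)\le\frac14e_r(y)+C_1d_{r,M}(y).
\]
Lemma~\ref{l.long} and \eqref{e.tele} therefore give, for $r\le r_0$,
\[
\cE(r)\le\tfrac14\cE(2r)+\tfrac14\cE(r)+C_1\bigl[\cE(r)-\cE(r/M)\bigr]+Cr^{\gamma_0}\cA .
\]
Equivalently,
\[
C_1\cE(r/M)\le\bigl(C_1-\tfrac34\bigr)\cE(r)+\tfrac14\cE(2r)+Cr^{\gamma_0}\cA .
\]
Inequality \eqref{e.tele}, applied at radius $2r$ with $2^n$ subcubes, shows that $\cE(r)\le\cE(2r)+Cr\cA$. Hence
\begin{equation}\label{e.hole}
\cE(r/M)\le\Bigl(1-\frac1{2C_1}\Bigr)\cE(2r)+Cr^{\gamma_0}\cA\qquad(r\le r_0).
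\end{equation}

Choose $\sigma_0=\sigma_0(\data)\in(0,1]$ with $c_1:=(2M)^{\sigma_0}\bigl(1-\frac1{2C_1}\bigr)<1$. Let $\sigma=\min\{\sigma_0,\gamma_0\}$ and $g(\rho):=\rho^{-\sigma}\cE(\rho)$. By \eqref{e.hole}, $g(\rho)\le c_1g(2M\rho)+C\cA$ for $\rho\le r_0/M$. By \eqref{e.crude}, $g\le C\cA$ on $[r_0/M,1/2]$. Iterating, we conclude that
\begin{equation}\label{e.decay}
\cE(\rho)\le C\rho^\sigma\cA\qquad(0<\rho\le1/2).
\end{equation}

\subsection{Differentiability in space}
Let $0<|h|\le1/8$ and $r=2|h|$. Apply \eqref{e.shift} with the increments $h$ and $0$, and then \eqref{e.decay}. The triangle inequality gives \eqref{e.space}. For $1/8<|h|\le1$, the estimate follows from $|V(\xi)|^2\le C(1+|\xi|^p)$.

\subsection{Differentiability in time}
Let $\varrho\in C_0^\infty(K_1)$ be a nonnegative mollifier. For $r\le1/4$, set $U_r:=\varrho_r*Du$, with convolution in space only. Jensen's inequality gives $|V(U_r)-V(\xi_r)|^2\le Ce_r$. By \eqref{e.shift} with $h=0$ and \eqref{e.decay},
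\begin{equation}\label{e.moll}
\int_{Q_2}|V(Du)-V(U_r)|^2dz\le Cr^\sigma\cA .
\end{equation}
Moving derivatives onto $\varrho_r$ and using \eqref{e.weak}, we have on $Q_2$
\[
|U_r|\le Cr^{-1-n/2}\sup_t\|u(\cdot,t)\|_{L^2(K_4)},\qquad|\partial_tU_r(y,t)|\le\frac C{r^2}\fint_{K_r(y)}(1+|Du|)^{p-1}dx .
\]
By \eqref{e.V}, $|V(\zeta)-V(\xi)|^2\le C(1+|\xi|+|\zeta|)^{p-1}|\zeta-\xi|$. Put $k:=2+(p-1)(n+2)/2$. For $|\tau|\le1$ it follows that
\[
\int_{Q_1}\bigl|V(U_r(y,t+\tau))-V(U_r(y,t))\bigr|^2dy\,dt\le C_u|\tau|r^{-k}.
\]
Combine this with \eqref{e.moll} and choose $r=\frac14|\tau|^{1/(k+\sigma)}$. Then
\[
\int_{Q_1}\bigl|V(Du(y,t+\tau))-V(Du(y,t))\bigr|^2dy\,dt\le C_u|\tau|^{\sigma/(k+\sigma)}=C_u|\tau|^{\theta/2}.
\]
Since $\theta\le\sigma$, this estimate, \eqref{e.space} and a finite covering of $\cK$ prove \eqref{e.spacetime}. \qed

\section{A regularity criterion on intrinsic cylinders}\label{s.eps}

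In this section $p>2n/(n+2)$ and (A1)--(A4) hold. The argument is the classical blow-up method; compare \cite{Ev} and, for parabolic excess estimates, \cite{DMS,BDM}. We give the proof because we need a threshold that is uniform in the slope and that also covers parabolic minimizers.

\begin{proposition}\label{p.eps}
Let $\omega$ be nondecreasing with $\omega(0+)=0$. There is $\eps_0=\eps_0(\data,\beta,\omega)>0$ with the following property. Let $u$ be a solution, $Q_\rho(z_0)\Subset\Omega_T$ and $\lambda:=\br\xi>0$. Suppose that \eqref{e.mod} holds for this $\xi$ and all $z\in Q_\rho(z_0)$. Put $\Lambda:=\max\{\lambda,\lambda^{-1}\}^{|p-2|/2}$. If
\begin{equation}\label{e.crit}
\Lambda^{n+4}\lambda^{-p}\fint_{Q_\rho(z_0)}|V(Du)-V(\xi)|^2dz+H\rho^\beta\le\eps_0,
\end{equation}
then $z_0\notin\Sigma$.
\end{proposition}

\subsection{Setup and local Caccioppoli inequality}
Let $r:=\rho/(2\Lambda)$. Then $Q_{2r}^\lambda(z_0)\subset Q_\rho(z_0)$, and the ratio of their measures is at most $\Lambda^{n+4}$. Also $r\max\{1,\lambda^{(2-p)/2}\}\le\rho$. Apply \eqref{e.scale} and drop the tildes. We may thus assume that $u$ is a solution near $\overline{Q_2}$ and that, for some $\xi_0$ with $\br{\xi_0}=1$,
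\begin{gather}
\fint_{Q_2}|V(Du)-V(\xi_0)|^2dz+H\le\eps_0,\label{e.small}\\
|D_\xi a(z,\zeta)-D_\xi a(z,\zeta')|\le\omega(|\zeta-\zeta'|)\quad\text{if }|\zeta-\xi_0|,|\zeta'-\xi_0|\le\tfrac12 .\label{e.mod1}
\end{gather}
We require $\eps_0\le\kappa_0/(2\sqrt n)$, so that Lemma~\ref{l.garding} applies on all subcubes of $K_2$. Write
\[
\varphi:=\varphi_1,\qquad\chi(s):=s^2+s^{\bar p}.
\]
Call an affine map $\ell$ \emph{admissible} if $|D\ell-\xi_0|\le1/4$. In that case $\varphi_{\br{D\ell}}\simeq\varphi\le C\chi$.

\begin{lemma}\label{l.cacc}
Let $\ell$ be admissible, $w:=u-\ell$ and $Q_r(z)\subset Q_2$, where $z=(x,t)$. Set
\[
\cS(s):=\sup_{|t'-t|<s^2}\int_{K_s(x)}|w(\cdot,t')|^2,\qquad\cD(s):=\int_{Q_s(z)}\varphi(|Dw|).
\]
For $r/2\le\rho_1<\rho_2\le r$ we have, with $C=C(\data)$,
\[
\cS(\rho_1)+\cD(\rho_1)\le C\int_{Q_{\rho_2}(z)}\chi\Bigl(\frac{|w|}{\rho_2-\rho_1}\Bigr)+CHr^\beta|Q_r| .
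\]
\end{lemma}

\begin{proof}
Assume $z=0$ and let $\rho_1\le s<s'\le\rho_2$. Take a cutoff $\eta\in C_0^\infty(K_{s'})$ with $\eta=1$ on $K_s$ and $|D\eta|\le C/(s'-s)$. Apply Lemmas~\ref{l.energy} and~\ref{l.garding} with $\phi=Sw=\eta w$ and $\xi=D\ell$. For a.e.\ $t$,
\begin{align*}
\frac12\frac d{dt}\int\eta|w|^2+c\int_{K_{s'}}\varphi(|Dw|)\le{}&C\int_{K_{s'}\setminus K_s}\varphi(|Dw|)\\
&+C\int_{K_{s'}}\chi\Bigl(\frac{|w|}{s'-s}\Bigr)+CHr^\beta|K_r| .
\end{align*}
Multiply by a time cutoff that equals $1$ for $|t|\le s^2$, vanishes for $|t|\ge s'^2$, and has derivative at most $C(s'-s)^{-2}$. Integrating gives
\begin{equation}\label{e.fill}
\cS(s)+\cD(s)\le C\bigl[\cD(s')-\cD(s)\bigr]+C\int_{Q_{\rho_2}}\chi\Bigl(\frac{|w|}{s'-s}\Bigr)+CHr^\beta|Q_r| .
\end{equation}
Add $C\cD(s)$ to both sides and divide by $C+1$. Lemma~\ref{l.iter} then gives the asserted bound for $\cD(\frac{\rho_1+\rho_2}2)$. Using \eqref{e.fill} once more, with $s=\rho_1$ and $s'=\frac{\rho_1+\rho_2}2$, gives the bound for $\cS(\rho_1)$.
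\end{proof}

\subsection{Gluing in time}

\begin{lemma}\label{l.glue}
Under \eqref{e.small}, there is an affine map $\ell$ with $D\ell=\xi_0$ and $\fint_{Q_1}\chi(|u-\ell|)\le o(1)$. Here $o(1)$ depends only on $\data$ and $\eps_0$, and tends to zero with $\eps_0$.
\end{lemma}

\begin{proof}
For each $\delta>0$ we have $\varphi'(s)+s^p\le\delta+C_\delta\varphi(s)$. So \eqref{e.small} and \eqref{e.V} imply
\begin{equation}\label{e.o1}
\int_{Q_2}\bigl[\varphi(|Du-\xi_0|)+\varphi'(|Du-\xi_0|)+|Du-\xi_0|^p\bigr]\le o(1).
\end{equation}
Fix $\varrho\in C_0^\infty(K_2)$ with integral one, and let $\bar u(t):=\int(u(x,t)-\xi_0x)\varrho(x)\,dx$. By \eqref{e.weak},
\[
\bar u'(t)=-\int\bigl[a(x,t,Du)-a(0,t,\xi_0)\bigr]D\varrho\,dx .
\]
The bracket is bounded by $C\varphi'(|Du-\xi_0|)+CH$. Hence $\osc_{(-4,4)}\bar u\le o(1)$. Put $\ell(x):=\bar u(0)+\xi_0x$ and $w:=u-\ell$. Poincar\'e's inequality on each time slice and \eqref{e.o1} give
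\[
\int_{Q_2}\varphi(|w|)\le o(1),\qquad Y:=\int_{Q_2}\bigl(|w|^p+|Dw|^p\bigr)\le o(1).
\]
If $p\ge2$, then $\chi\simeq\varphi$ and the proof is complete.

Let $p<2$, so that $\chi(s)=2s^2$. Put $p_*:=2n/(n+2)\in[1,p)$. The embedding $W^{1,p_*}\subset L^2$ gives, for $1\le s\le2$,
\[
\int_{Q_s}|w|^2\le\cS(s)^{\frac2{n+2}}\int_{-4}^4\|w(\cdot,t)\|_{L^2(K_2)}^{p_*}dt\le C\cS(s)^{\frac2{n+2}}Y^{p_*/p}.
\]
Insert this in Lemma~\ref{l.cacc} and use Young's inequality. For $1\le\rho_1<\rho_2\le2$,
\[
\cS(\rho_1)\le\tfrac12\cS(\rho_2)+C(\rho_2-\rho_1)^{-\frac{2(n+2)}n}Y^{2/p}+CH .
\]
Lemma~\ref{l.iter} yields $\cS(1)\le C(Y^{2/p}+H)\le o(1)$, which proves the claim.
\end{proof}

\subsection{Excess decay}
Define
\[
\Psi(z,r,\ell):=\fint_{Q_r(z)}\chi\Bigl(\frac{|u-\ell|}r\Bigr)+Hr^\beta .
\]

\begin{lemma}\label{l.decay}
There are $\vartheta\in(0,1/4)$ and $C_*<\infty$, depending on $\data$ and $\beta$, and $\eps_1>0$, depending also on $\omega$, with the following property. Suppose that $Q_r(z)\subset Q_2$, $\ell$ is admissible and $\Psi(z,r,\ell)\le\eps_1$. Then some affine map $\ell'$ satisfies
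\[
|D\ell'-D\ell|\le C_*\Psi(z,r,\ell)^{1/2},\qquad\Psi(z,\vartheta r,\ell')\le\tfrac14\Psi(z,r,\ell).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The linear system.}
Let $A=D_\xi a(z,\xi)$ with $|\xi-\xi_0|\le1/4$. Use (A1), and (A3) with $s\phi$ as $s\to0$. With constants depending only on $\data$, we get
\begin{equation}\label{e.LH}
|A|\le C,\qquad\int AD\phi\cdot D\phi\ge c\int|D\phi|^2\quad\text{for all }\phi\in C_0^\infty(\R^n;\R^N).
\end{equation}
Suppose that $A$ is any constant tensor satisfying \eqref{e.LH}, and that $\partial_tv=\Div(ADv)$ in distributions in $Q_{1/2}$, with $\int_{Q_{1/2}}|v|^2\le|Q_1|$. Energy estimates for the derivatives of its mollifications show that $v$ is smooth, with all derivatives bounded on $Q_{1/4}$ in terms of $\data$. So there is $C_*=C_*(\data)$ such that $l(x):=v(0)+Dv(0)x$ satisfies
\begin{equation}\label{e.lin}
|Dl|\le C_*,\qquad|v-l|\le C_*\vartheta^2\ \text{ on }Q_\vartheta\quad\text{for all }\vartheta\le1/4 .
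\end{equation}
Fix $\vartheta\in(0,1/4)$ with $2C_*^2\vartheta^2+\vartheta^\beta\le1/8$.

\emph{Step 2: Blow-up.}
The case $\Psi=0$ is trivial. Suppose that no $\eps_1$ works. After rescaling to $z=0$ and $r=1$, we obtain counterexamples $a_k,u_k,\ell_k$ with
\[
0<\lambda_k^2:=\fint_{Q_1}\chi(|u_k-\ell_k|)+H_k\longrightarrow0 .
\]
Let $\xi_k:=D\ell_k$ and $v_k:=(u_k-\ell_k)/\lambda_k$. Then $\int_{Q_1}|v_k|^2\le|Q_1|$, and Lemma~\ref{l.cacc} gives
\begin{equation}\label{e.bd}
\sup_{|t|<1/4}\int_{K_{1/2}}|v_k|^2+\lambda_k^{-2}\int_{Q_{1/2}}\varphi(\lambda_k|Dv_k|)\le C .
\end{equation}
In particular, $Dv_k$ is bounded in $L^{\underline p}(Q_{1/2})$. We have $\partial_tv_k=\Div G_k$, where
\[
G_k:=\lambda_k^{-1}\bigl[a_k(z,\xi_k+\lambda_kDv_k)-a_k(0,\xi_k)\bigr].
\]
Let $A_k:=D_\xi a_k(0,\xi_k)$. We claim that
\begin{equation}\label{e.flux}
G_k-A_kDv_k\to0\quad\text{in }L^1(Q_{1/2}).
\end{equation}
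Write $s_k:=\lambda_k|Dv_k|$. Since $H_k\le\lambda_k^2$, replacing $z$ by $0$ in $G_k$ changes it by at most $C\lambda_k(1+\varphi(s_k))$. This tends to zero in $L^1$. After this replacement, fix $\delta\in(0,1/4]$. Where $s_k\le\delta$, \eqref{e.mod1} bounds the difference in \eqref{e.flux} by $\omega(\delta)|Dv_k|$. Where $s_k>\delta$, the difference is at most
\[
C\lambda_k^{-1}\bigl(\varphi'(s_k)+s_k\bigr)\le C_\delta\lambda_k^{-1}\varphi(s_k),
\]
whose integral is at most $C_\delta\lambda_k$ by \eqref{e.bd}. Letting $k\to\infty$ and then $\delta\to0$ proves \eqref{e.flux}.

\emph{Step 3: The conclusion.}
By \eqref{e.flux}, $G_k$ is bounded in $L^1$. The Aubin--Lions lemma, in the form that allows time derivatives bounded in $L^1$ \cite[Corollary 4]{Sim}, gives a subsequence $v_k\to v$ in $L^{\underline p}(Q_{1/2})$. By \eqref{e.bd} and the parabolic Sobolev inequality, $v_k$ is bounded in $L^{\underline p(n+2)/n}(Q_{1/2})$. This exponent exceeds $2$, so $v_k\to v$ in $L^2(Q_{1/2})$. We may assume that $A_k\to A$. Then $A$ satisfies \eqref{e.LH} and $\partial_tv=\Div(ADv)$, so \eqref{e.lin} holds.

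If $p>2$, consider $\lambda_k^{1-2/p}v_k$. By \eqref{e.bd}, its gradient is bounded in $L^p(Q_{1/2})$, and it tends to zero in $L^\infty(L^2)$. The Gagliardo--Nirenberg inequality gives $\lambda_k^{p-2}\int_{Q_{1/2}}|v_k|^p\to0$.

Put $\ell_k':=\ell_k+\lambda_kl$. Then $|D\ell_k'-D\ell_k|\le C_*\lambda_k$, and in all cases
\[
\limsup_{k\to\infty}\lambda_k^{-2}\Bigl[\fint_{Q_\vartheta}\chi\Bigl(\frac{|u_k-\ell_k'|}\vartheta\Bigr)+H_k\vartheta^\beta\Bigr]\le2C_*^2\vartheta^2+\vartheta^\beta\le\frac18 .
\]
So the conclusion holds for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.eps}]
Let $\ell_0$ be given by Lemma~\ref{l.glue}. If $\eps_0$ is small enough, then for all $z\in Q_{1/2}$,
\[
\Psi(z,\tfrac12,\ell_0)\le\eps_2:=\min\{1,\eps_1,(8C_*)^{-2}\}.
\]
Fix such a $z$ and put $r_j:=\vartheta^j/2$. Lemma~\ref{l.decay} inductively gives affine maps $\ell_j$ with
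\[
\Psi(z,r_j,\ell_j)\le4^{-j}\eps_2,\qquad|D\ell_{j+1}-D\ell_j|\le2^{-j-3}.
\]
The second bound keeps every $\ell_j$ admissible, so the induction continues. By Lemma~\ref{l.cacc} and Jensen's inequality,
\[
\fint_{Q_{r_j/2}(z)}|Du-D\ell_j|\le C2^{-j}\qquad(j\ge0,\ z\in Q_{1/2}).
\]
Thus the mean oscillation of $Du$ decays like a positive power of the radius, uniformly in $z$. The parabolic version of Campanato's theorem~\cite{DaP} shows that $Du$ is H\"older continuous in $Q_{1/4}$.
\end{proof}

\section{Proof of Theorem~\ref{t.sing}}\label{s.sing}

\subsection{A packing estimate}
We return to the original variables. Fix a compact $\cK\subset\Omega_T$. From now on constants may depend on $u$, $a$ and $\cK$. Write $g:=V(Du)$ and
\[
\Phi(z,\rho):=\fint_{Q_\rho(z)}\bigl|g-(g)_{Q_\rho(z)}\bigr|^2 .
\]
Let $\rho$ be small, and let $Q_\rho(z_i)$ be pairwise disjoint, with $z_i\in\cK$. The difference of two points of $Q_\rho(z_i)$ lies in $Q_{2\rho}$. By Jensen's inequality and \eqref{e.spacetime}, applied on a slightly larger compact set,
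\begin{equation}\label{e.pack}
\sum_i|Q_\rho|\,\Phi(z_i,\rho)\le C\fint_{Q_{2\rho}}\sum_i\int_{Q_\rho(z_i)}|g(z+z')-g(z)|^2dz\,dz'\le C\rho^\theta .
\end{equation}

\subsection{The Hausdorff dimension}
Fix $\eps\in(0,\theta)$. For $\rho_j:=2^{-j}$ with $j$ large, let
\[
B_j:=\{z\in\cK:\Phi(z,\rho_j)>\rho_j^\eps\}.
\]
By \eqref{e.pack}, a maximal disjoint family of cylinders of radius $\rho_j$ centred in $B_j$ has at most $C\rho_j^{-(n+2-\theta+\eps)}$ members. The concentric cylinders of radius $2\rho_j$ cover $B_j$. Summing over large $j$, we see that $B:=\limsup_jB_j$ has parabolic dimension at most $n+2-\theta+\eps$.

If $z\in\cK\setminus B$, then for all large $j$,
\[
\bigl|(g)_{Q_{\rho_{j+1}}(z)}-(g)_{Q_{\rho_j}(z)}\bigr|^2\le C\Phi(z,\rho_j)\le C\rho_j^\eps .
\]
So these means converge to $V(\xi)$ for some $\xi$, and \eqref{e.leb} holds. Hence $\cN\cap\cK\subset B$. Letting $\eps\to0$ and exhausting $\Omega_T$ gives $\dim_{\mathcal P}\cN\le n+2-\theta$.

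Now suppose that \eqref{e.leb} holds at $z_0$ with $\br\xi>0$. By (A4), $D_\xi a(z,\zeta)$ is uniformly continuous for $z$ near $z_0$ and $|\zeta-\xi|\le\br\xi/2$. So \eqref{e.mod} holds there, for this $\xi$ and some $\omega$. By \eqref{e.leb}, condition \eqref{e.crit} holds for small $\rho$, and hence $z_0\notin\Sigma$. Since $\br\xi=0$ only when $\mu=0$ and $\xi=0$, this proves (i).

\subsection{The Minkowski dimension}
Assume $\mu>0$ and (A5). Then one threshold $\eps_0$ in Proposition~\ref{p.eps} serves for all $\xi$. Let $\rho$ be small, with $H\rho^\beta\le\eps_0/2$, and let $z\in\Sigma\cap\cK$. Define $\xi$ by $V(\xi)=(g)_{Q_\rho(z)}$, and put
\[
\lambda:=\br\xi\ge\mu,\qquad\Gamma(z,\rho):=\fint_{Q_\rho(z)}(1+|Du|^p),\qquad k_1:=\frac{(n+4)|p-2|}2 .
\]
Then $\lambda^p\le C(1+|V(\xi)|^2)\le C\Gamma(z,\rho)$, and $\Lambda^{n+4}\lambda^{-p}\le C\lambda^{k_1}$ because $\lambda\ge\mu$. As $z$ is singular, \eqref{e.crit} fails. Therefore $1\le C\Phi(z,\rho)\Gamma(z,\rho)^{k_1/p}$. Raising this to the power $b=p/(p+k_1)$ gives
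\[
1\le C\,\Phi(z,\rho)^b\,\Gamma(z,\rho)^{1-b}.
\]
Take a maximal disjoint family $Q_\rho(z_i)$ with $z_i\in\Sigma\cap\cK$. By H\"older's inequality and \eqref{e.pack},
\[
\sum_i|Q_\rho|\le C\Bigl(\sum_i|Q_\rho|\Phi(z_i,\rho)\Bigr)^b\Bigl(\int_{\Omega_T}(1+|Du|^p)\,dz\Bigr)^{1-b}\le C\rho^{b\theta}.
\]
Every cylinder $Q_\rho(z)$ with $z\in\Sigma\cap\cK$ lies in some $Q_{3\rho}(z_i)$. This proves (ii). \qed

\end{document}
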